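# Exotic Stein fillings of unit cotangent bundles of spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two homotopy spheres of even dimension $n\ge 8$ whose difference is divisible by $2$ have contactomorphic unit cotangent bundles. We deduce that the Stein fillings of the standard $S^*S^{10}$ are unique up to diffeomorphism but not up to symplectomorphism, and that the number of such fillings of $S^*S^n$ is unbounded in $n$. We also construct a filling of $\partial(D^*S^8\times\mathbb D)$ that is smoothly, but not symplectically, standard relative to its boundary.

## 1. Introduction

Write $D^*Q$ for the cotangent disc bundle of a closed manifold $Q$, and $S^*Q$ for its contact boundary. Write $\Theta_n$ for the group of oriented homotopy $n$-spheres.

### Known results

The Stein fillings of $S^3$, $S^*S^2$ and $S^*T^2$ are unique up to symplectic deformation, by work of Gromov, McDuff, Hind and Wendl (see the account in [KO]). In higher dimensions, uniqueness is known only up to diffeomorphism. The main cases are:

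- the standard sphere (Eliashberg–Floer–McDuff [Mc]);
- simply connected subcritically fillable manifolds (Barth–Geiges–Zehmisch [BGZ]);
- $\partial(V\times\mathbb D)$ for a Liouville domain $V$, when $\pi_1$ is abelian with trivial Whitehead group (Zhou [Z1]);
- $S^*T^n$ [BGM, GKZ], $S^*S^{2d+1}$ [BSZ, KO], and Stein fillings of $S^*\mathbb{RP}^n$ [Z2].

The basic question is whether such smooth uniqueness always comes from symplectic uniqueness. Higher-dimensional contact manifolds with many topologically different Stein fillings exist [O]. To our knowledge, no example was known whose Stein fillings are unique smoothly but not symplectically.

A related question is how much of the smooth structure of $Q$ is remembered by $S^*Q$. For $T^*Q$, the work of Abouzaid [A] and Ekholm–Kragh–Smith [EKS] in odd dimensions was followed by this theorem of Abouzaid, Álvarez-Gavela, Courte and Kragh. See also Porcelli–Smith [PS].

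**Theorem 1** ([AACK, Lemma 5.4]). *If a homotopy $n$-sphere $\Sigma_1$ has a Lagrangian embedding in the cotangent bundle of a homotopy sphere $\Sigma_0$, then, for compatible orientations, $\Sigma_0-\Sigma_1$ is $2$-torsion in $\Theta_n/bP_{n+1}$.*

For even $n$ one has $bP_{n+1}=0$ [KM].

### New results

We show that in even dimensions the contact boundary forgets all the odd torsion that Theorem 1 detects.

**Theorem A.** *Let $n\ge8$ be even and let $\Sigma_0,\Sigma_1\in\Theta_n$. If $\Sigma_0-\Sigma_1\in2\Theta_n$, then $S^*\Sigma_0$ and $S^*\Sigma_1$ are contactomorphic.*

These appear to be the first non-diffeomorphic closed manifolds with contactomorphic unit cotangent bundles. In particular, for every $\Sigma\in2\Theta_n$, the manifold $S^*\Sigma$ has a contact form whose Reeb flow is a free circle action.

**Theorem B.** *Let $n\ge 8$ be even, and let $k$ be the order of the odd part of $\Theta_n$.*

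1. *The standard $S^*S^n$ has at least $(k+1)/2$ Stein fillings that are diffeomorphic to $D^*S^n$ and have pairwise non-symplectomorphic completions.*
2. *If $n\equiv2\pmod 4$, every Stein filling of $S^*S^n$ is diffeomorphic to $D^*S^n$.*

Since $\Theta_{10}=\mathbb Z/6$, smooth uniqueness holds and symplectic uniqueness fails for $S^*S^{10}$. For an odd prime $p$, put $n=2p(p-1)-2$, which is $2$ mod $4$. Toda's element $\beta_1$ gives $\mathbb Z/p\subset\Theta_n$, so there are at least $(p+1)/2$ fillings.

Zhou [Z1] also asks whether the smooth type of a filling of $\partial(V\times\mathbb D)$ is unique relative to the boundary. The symplectic version of that question has a negative answer.

**Theorem C.** *Let $V=D^*S^8$. There is a Liouville filling $W$ of $\partial(V\times\mathbb D)$ such that the given identification of the ends of $\widehat W$ and $\widehat V\times\mathbb C$ agrees, outside a compact set, with a global diffeomorphism but with no global symplectomorphism.*

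We do not settle symplectic uniqueness for the standard sphere, or for $\partial(V\times\mathbb D)$ when the boundary identification is forgotten.

**Method.** The manifold $S^*\Sigma$ is an open book whose monodromy is a product of two differently parametrised Dehn twists. We reglue it along a Legendrian sphere by the quotient of two such twists. The main point (Proposition 2) is that the result does not depend on how the Legendrian is parametrised. To see this, we join two parametrisations through Legendrian *immersions*. Each crossing changes the contact manifold by a fixed commutator supported in a ball, in the spirit of Milnor's plumbing pairing, and the crossings cancel algebraically. Theorem A uses neither holomorphic curves nor Theorem 1.

### Conventions

We use the following results of Kervaire–Milnor, Smale and Cerf [KM, C], valid for $d\ge7$.

- **(T1)** The group $\Theta_d$ is finite. The map $g\mapsto\Sigma_g=D^d\cup_gD^d$ gives isomorphisms $\pi_0\mathrm{Diff}_c(\mathbb R^{d-1})\cong\pi_0\mathrm{Diff}^+(S^{d-1})\cong\Theta_d$.
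- **(T2)** Every class in $\pi_0\mathrm{Diff}_c(\mathbb R^{d-1})$ is represented by the suspension $(w,t)\mapsto(f_t(w),t)$ of a loop in $\mathrm{Diff}_c(\mathbb R^{d-2})$.

In §§2–4, $m=n-1\ge7$ is odd and $Y$ is a closed connected cooriented contact manifold of dimension $2m+1$. The symbol $\cong$ between contact manifolds means contactomorphic. We put
$$M=T^*S^m,\qquad \lambda=p\,dq,\qquad M_r=\{|p|\le r\}.$$
The cotangent lift of a diffeomorphism $g$ is denoted $\hat g$. On $\mathbb R^{2m}$ we use $\lambda_0=\frac12(y\,dx-x\,dy)$.

## 2. Regluing a contact manifold

Let $\alpha$ be a contact form on $Y$. A *box* is an embedded $P\times[a,b]\subset Y$ on which $\alpha=dz+\lambda_P$. Here $P$ is a compact connected $2m$-manifold with corners, and $\lambda_P$ is a $1$-form on $P$.

A diffeomorphism $\Phi$ supported in the interior of $P$ is *admissible* if
$$\Phi^*\lambda_P=\lambda_P+du,$$
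where $u$ is supported in the interior and $u>a-b$. In that case, replace the box by
$$\{(v,z): a\le z\le b+u(v)\}$$
with the form $dz+\lambda_P$. Attach the bottom and sides by the identity, and the top by $(v,z)\mapsto(\Phi(v),z-u(v))$. These maps preserve the form, so we obtain a closed connected contact manifold $Y(P,\Phi)$. Its Reeb flow crosses the new piece with holonomy $\Phi$.

The construction has three properties.

- **(R1)** Suppose a box is replaced by another compact piece, with no change near its boundary. Suppose every Reeb trajectory in the new piece runs from the bottom to the top, with holonomy $\Phi$. Then the result is $Y(P,\Phi)$. Indeed, flowing from the bottom identifies the new piece with the model above.
- **(R2)** If all the data vary smoothly, the contactomorphism type does not change, by Gray's theorem.
- **(R3)** Regluing by $\Phi$ in the lower half of a box and by $\Psi$ in the upper half gives $Y(P,\Psi\Phi)$, by (R1).

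**Along a Legendrian sphere.** Let $\iota:S^m\to Y$ be a Legendrian embedding. By the neighbourhood theorem, it extends to a box $M_\varepsilon\times[-T,T]$ with $\lambda_P=\lambda$.

Let $\varphi\in\mathrm{Symp}_c(M)$. Since $H^1_c(M;\mathbb R)=0$, we have $\varphi^*\lambda=\lambda+du$ with $u$ compactly supported. Let $\varphi_r$ be the conjugate of $\varphi$ by the dilation $p\mapsto rp$. Its primitive $u_r$ is $O(r)$, so it is admissible for small $r$. Define
$$Y(\iota,\varphi)=Y(M_\varepsilon,\varphi_r).$$

Two boxes extending $\iota$ differ by a germ of strict contactomorphism of the form
$$(q,p,z)\mapsto\big(q+O(|p|),\ p+O(|p|^2),\ z+O(|p|^2)\big).$$
Conjugating by $(q,p,z)\mapsto(q,tp,tz)$ and letting $t\to0$ deforms this germ smoothly to the identity. The neighbourhood theorem also holds with parameters. So by (R2), $Y(\iota,\varphi)$ depends only on the isotopy class of the *parametrised* Legendrian $\iota$ and on the class of $\varphi$ in $\pi_0\mathrm{Symp}_c(M)$.

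Composing a box for $\iota$ with $\hat g$ gives a box for $\iota\circ g$. Hence
$$Y(\iota\circ g,\varphi)\cong Y(\iota,\hat g\varphi\hat g^{-1}).\tag{1}$$

**In a ball.** Let $\beta\in\mathrm{Symp}_c(\mathbb R^{2m})$. Conjugate it by a small dilation, and reglue in a Darboux box $B^{2m}\times[-T,T]$ with $\lambda_P=\lambda_0$. Call the result $Y[\beta]$. Since $Y$ is connected, any two Darboux boxes can be joined by a family after shrinking. So $Y[\beta]$ depends only on $Y$ and the isotopy class of $\beta$. By (R3),
$$Y[\beta][\beta']\cong Y[\beta'\beta],\qquad Y[\mathrm{id}]\cong Y.\tag{2}$$

## 3. Independence of the parametrisation

Let $a_1,a_2$ be the poles of $S^m$.

**Proposition 2.** *Suppose $\varphi\in\mathrm{Symp}_c(M)$ maps each of the fibres $T^*_{a_1}S^m$ and $T^*_{a_2}S^m$ onto itself. Then*
$$Y(\iota\circ g,\varphi)\cong Y(\iota,\varphi)$$
*for every Legendrian embedding $\iota:S^m\to Y$ and every $g\in\mathrm{Diff}^+(S^m)$.*

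A *crossing* is a Legendrian immersion $S^m\to Y$ with exactly one double point, at which the two tangent planes span the contact hyperplane. Near the double point there are coordinates with $\alpha=dz+\lambda_0$ in which the branches are
$$L_1=\{y=0,\ z=0\},\qquad L_2=\{x=0,\ z=0\}.$$
To find them, straighten the two transverse Lagrangian projections in a Darboux chart and lift.

Changing the signs of $x_1$ and $y_1$ reverses the coordinate orientations of both branches. Since $m$ is odd, exchanging the branches changes the sign of their intersection in the contact hyperplane. So there is exactly one numbering of the branches for which $x$ and $y$ can be chosen as positively oriented coordinates on $L_1$ and $L_2$. We always use this numbering.

The Legendrian embeddings close to a crossing fall into two connected families, according to whether $L_1$ passes above or below $L_2$ in the $z$-direction. We call them the *resolutions* $\iota_+$ and $\iota_-$.

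**Lemma 3.** *For $\varphi$ as in Proposition 2, there is a class $\beta\in\pi_0\mathrm{Symp}_c(\mathbb R^{2m})$, depending only on $\varphi$, such that every crossing satisfies*
$$Y(\iota_+,\varphi)\cong Y(\iota_-,\varphi)[\beta].$$

*Proof.* **Step 1: the class $\beta$.** Fix oriented coordinates $q$ on disjoint discs centred at $a_1$ and $a_2$. In this proof, measure $|p|$ with a metric that is Euclidean on these discs. After a dilation, $\varphi$ is supported in the interior of $M_1$.

The map $\varphi$ is smooth, compactly supported, and preserves the two fibres. So there is $C\ge1$ such that, near either pole, $\varphi$ changes $|q|$ by a factor between $1/C$ and $C$. The same constant works for every $\varphi_r$.

Map the parts of $M$ over the two discs to $\mathbb R^{2m}$ by
$$\kappa_1(q,p)=(q,p),\qquad\kappa_2(q,p)=(-p,q).$$
Both maps satisfy $\kappa_i^*\lambda_0=\lambda-d(p\cdot q/2)$. Put $A_i=\kappa_i\varphi_r\kappa_i^{-1}$. These symplectomorphisms, and the composites below, are defined on a small ball $B$ about $0$ that is independent of $r$.

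The map $A_1$ is supported in $\{|y|<r\}$ and changes $|x|$ by a factor between $1/C$ and $C$. The same holds for $A_2$ with $x$ and $y$ exchanged. Therefore
$$A_1A_2=A_2A_1=\begin{cases}A_1&\text{where }|x|>Cr,\\ A_2&\text{where }|y|>Cr.\end{cases}\tag{3}$$
For small $r$, the commutator
$$\beta_r=(A_2A_1)^{-1}A_1A_2$$
is thus supported in $N=\{|x|,|y|\le Cr\}\subset B$. It extends by the identity to an element of $\mathrm{Symp}_c(\mathbb R^{2m})$ depending smoothly on $r$. Let $\beta$ be its class.

**Step 2: a box containing the crossing.** Let $\iota_0$ be a crossing. By the disc theorem, after reparametrising by a diffeomorphism isotopic to the identity, we have
$$\iota_0(q)=(q,0,0)\text{ near }a_1,\qquad \iota_0(q)=(0,q,0)\text{ near }a_2.$$
Near the poles, the maps $(v,z)\mapsto(\kappa_i(v),z+p\cdot q/2)$ pull $\alpha$ back to $dz+\lambda$. By the relative neighbourhood theorem, they extend to an immersion $J$ of a neighbourhood of the zero section of $M\times\mathbb R$, with $J|_{S^m}=\iota_0$ and $J^*\alpha=dz+\lambda$.

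Choose a function $h$ on $M$ that is linear in $p$, supported over the two discs, and equal to $p\cdot q/2$ near the poles. Put $j(v)=J(v,-h(v))$. Then $j^*\alpha=\lambda-dh$, and $j=(\kappa_i,0)$ near $a_i$.

For small $\varepsilon$, the image $P=j(M_\varepsilon)$ is an embedded hypersurface transverse to the Reeb field. It is a self-plumbing of $M_\varepsilon$. The Reeb flow gives a box $P\times[-T,T]$ with $\lambda_P=\alpha|_P$. Shrink $B$ so that it, and its images under the composites in Step 1, lie in the part of $P$ where $j=(\kappa_i,0)$.

Choose $\chi:S^m\to[0,1]$ equal to $1$ on the first disc and $0$ on the second. For small $\delta$, put
$$j_\delta(q,p)=j(q,\,p-\delta\,d\chi),\qquad h_\delta=h+\delta\chi .$$
Then $j_\delta^*\lambda_P=\lambda-dh_\delta$. So the map
$$J_\delta(v,z)=(j_\delta(v),\,z+h_\delta(v))\in P\times[-T,T]$$
pulls $\alpha$ back to $dz+\lambda$. Its restriction to the zero section is $\iota_+$ for $\delta>0$ and $\iota_-$ for $\delta<0$.

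Fix $0<\delta_0\ll\varepsilon,T$, and then take $r\ll\delta_0$ so small that $N\subset B$. Each of $J_{\pm\delta_0}$ embeds $M_r\times[-\delta_0/4,\delta_0/4]$. We use these two small boxes to form $Y(\iota_\pm,\varphi)$.

**Step 3: two holonomies.** For $|\delta|\le\delta_0$, define $\Phi^\pm_\delta:P\to P$ as follows.

- On $B$, put $\Phi^+_\delta=A_1A_2$ and $\Phi^-_\delta=A_2A_1$.
- Outside $N$, let both maps be $j_\delta\varphi_rj_\delta^{-1}$ on $j_\delta(M_r)$, and the identity elsewhere.

The map $j_\delta|_{M_r}$ is injective except over $N$, and the two definitions agree on $B\setminus N$ by (3). Each $\Phi^\pm_\delta$ is a local symplectomorphism equal to the identity near $\partial P$, so it is a diffeomorphism.

The map $\varphi_r$ changes $\lambda-dh_\delta$ by the differential of
$$w=u_r+h_\delta-h_\delta\circ\varphi_r ,$$
which is supported in the interior of $M_r$. Put $w_i=w\circ\kappa_i^{-1}$. On $B$, the maps $\Phi_\delta^+$ and $\Phi_\delta^-$ have primitives $w_2+w_1\circ A_2$ and $w_1+w_2\circ A_1$. By the estimate that gave (3), both agree on $B\setminus N$ with $w\circ j_\delta^{-1}$, extended by zero. So $\Phi^\pm_\delta$ has a global primitive of size $O(\delta_0+r)\ll T$, and is admissible.

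Now follow the Reeb flow of $Y(\iota_+,\varphi)$ through the large box. A trajectory entering the small box over $v\in M_r$ leaves it over $\varphi_r(v)$. It can enter a second time only if it has just left the lower sheet, near $a_2$, at a point where the sheets overlap. It then enters the upper sheet, near $a_1$. It also leaves near $a_1$, because $|q|$ grows by a factor of at most $C$, and no sheet lies above it there. The same reasoning applies backwards in time.

So every trajectory runs from bottom to top, with holonomy $\Phi^+_{\delta_0}$. For $\iota_-$ the sheets are in the opposite order, and the holonomy is $\Phi^-_{-\delta_0}$. By (R1) and (R2),
$$Y(\iota_\pm,\varphi)\cong Y(P,\Phi^\pm_{\pm\delta_0})\cong Y(P,\Phi^\pm_0).$$
Finally, $\Phi_0^+=\Phi_0^-\beta_r$, and $\lambda_P=\lambda_0$ on $B$. By (R3), $Y(P,\Phi^+_0)\cong Y(P,\Phi_0^-)[\beta]$. ∎

**Lemma 4.** *The embeddings $\iota$ and $\iota\circ g$ are joined by a path of Legendrian immersions that are embeddings except at finitely many crossings. The path passes from $\iota_-$ to $\iota_+$ exactly as often as from $\iota_+$ to $\iota_-$.*

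*Proof.* Every compact subset of $J^1S^m=M\times\mathbb R$ can be contracted into a neighbourhood of the zero section. So we may take $\iota$ to be the zero section of $J^1S^m$. By (T1), we may assume that $g$ is supported in a coordinate disc.

By Gromov's $h$-principle [EM, Chapter 16], regular homotopy classes of Legendrian immersions correspond to homotopy classes of fibrewise complex isomorphisms $TS^m\otimes\mathbb C\to\xi$, where $\xi$ is the contact structure. The map $g$ is homotopic to the identity within the disc. So $\iota\circ g$ is regularly homotopic to $\iota$ provided that
$$[Dg]\in\pi_m\,GL_m(\mathbb C)=\mathbb Z$$
vanishes. By the chain rule, $g\mapsto[Dg]$ is a homomorphism on the finite group $\Theta_{m+1}$, so it is zero.

Choose a generic regular homotopy $\iota_t$, constant near its ends. It consists of embeddings except at finitely many crossings, where it passes transversally from one resolution to the other.

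The maps $\iota_0$ and $\iota_1$ have the same oriented image. So the trace $(q,t)\mapsto(\iota_t(q),t)$ closes up to an immersion of a closed oriented $n$-manifold $Z$ in $J^1S^m\times S^1$. Its double points are the crossings. Since $n$ is even, each has a sign. In the coordinates above, this sign is a fixed constant times the sign of the $z$-velocity of $L_1$ relative to $L_2$.

Let $I$ be the signed count of double points. Whitney's formula reads
$$[Z]\cdot[Z]=e(\nu_Z)+2I .$$
The left side is zero because translation in $z$ displaces $Z$. The normal Euler number $e(\nu_Z)$ is zero because $\partial_z$ is nowhere tangent to $Z$. Hence $I=0$. ∎

*Proof of Proposition 2.* Follow the path of Lemma 4. Between crossings, $Y(\iota_t,\varphi)$ does not change. At a crossing it changes by $[\beta]$ or $[\beta^{-1}]$, by Lemma 3 and (2). The two cases occur equally often, so the total change is trivial by (2). ∎

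## 4. Proof of Theorem A

Write $M=\{(q,p)\in\mathbb R^n\times\mathbb R^n:|q|=1,\ q\cdot p=0\}$. The model Dehn twist is
$$\tau(q,p)=\Big(q\cos\theta+\frac p{|p|}\sin\theta,\ \ p\cos\theta-|p|\,q\sin\theta\Big).$$
Here $\theta=\theta(|p|)$ equals $\pm\pi$ for small $|p|$ and $0$ for large $|p|$. The sign is chosen to make $\tau$ right-handed and plays no further role. For $f\in\mathrm{Diff}^+(S^m)$, put
$$\tau_f=\hat f\tau\hat f^{-1}.$$
These reparametrised twists were studied by Dimitroglou Rizell and Evans [DE].

For $\psi\in\mathrm{Symp}_c(M)$, let $\mathrm{OB}(\psi)$ be the contact open book with monodromy $\psi$ whose page is a large disc bundle in $M$. It depends only on the isotopy class of $\psi$, and is unchanged when $\psi$ is conjugated by a cotangent lift. If $\iota$ is the zero section of a page, then by construction
$$\mathrm{OB}(\psi)(\iota,\varphi)\cong\mathrm{OB}(\varphi\psi).\tag{4}$$

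We use three standard facts.

- $\mathrm{OB}(\tau)$ is the Milnor open book of $\sum z_i^2$ on $\partial B^{2n}$. The zero section $\iota$ of a page is the standard Legendrian $\mathbb R^n\cap\partial B^{2n}$.
- Attaching a Weinstein handle to $B^{2n}$ along $\iota\circ f$ gives $D^*\Sigma_f$. This is the Weinstein structure defined by a Morse function on $\Sigma_f$ with two critical points [CE, Chapter 11].
- Legendrian surgery along a parametrised Legendrian sphere in a page composes the monodromy with the Dehn twist defined by the same parametrisation [vK].

Together they give $\mathrm{OB}(\tau_f\tau)\cong S^*\Sigma_f$; compare the Lefschetz fibrations in [S, DE]. After conjugating,
$$\mathrm{OB}(\tau_f\tau_g)\cong S^*(\Sigma_f-\Sigma_g).\tag{5}$$

**Lemma 5.** *The class of $\tau$ is central in $\pi_0\mathrm{Symp}_c(M)$.*

*Proof.* Near the zero section, $\tau$ equals the cotangent lift $\hat a$ of the antipodal map $a$. By dilation, any class has a representative $\varphi$ supported there. Then $\tau\varphi\tau^{-1}=\hat a\varphi\hat a^{-1}$. Since $m$ is odd, $a$ lies in the connected group $SO(m+1)$. So $\hat a\varphi\hat a^{-1}$ is isotopic to $\varphi$. ∎

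**Lemma 6.** *Every class in $\Theta_n$ equals $\Sigma_f$ for some $f$ such that $\sigma=\tau_f\tau^{-1}$ preserves the fibres over both poles.*

*Proof.* Use polar coordinates $(\rho,w)\in(0,\pi)\times S^{m-1}$. By (T2), we may take $f(\rho,w)=(\rho,f_\rho(w))$, equal to the identity near the poles.

Let $K$ be the fibre over a pole. Geodesics from a pole are meridians. So $\tau^{-1}(K)$ consists of covectors over the poles and covectors of the form $c\,d\rho$. It is also invariant under the rotations fixing the poles.

The map $\hat f$ fixes the covectors over the poles and sends $(\rho,w,c\,d\rho)$ to $(\rho,f_\rho(w),c\,d\rho)$. It therefore preserves both $K$ and $\tau^{-1}(K)$. Hence $\sigma=\hat f\tau\hat f^{-1}\tau^{-1}$ preserves $K$. ∎

*Proof of Theorem A.* Choose $g$ with $\Sigma_0-\Sigma_1=2\Sigma_g$. Choose $f$ as in Lemma 6 with $\Sigma_f=\Sigma_1+\Sigma_g$. Let $Y=\mathrm{OB}(\tau_g\tau)$, and let $\iota$ be the zero section of a page.

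We have $\hat g\sigma\hat g^{-1}=\tau_{gf}\tau_g^{-1}$. By (1), (4) and (5),
$$Y(\iota\circ g,\sigma)\cong\mathrm{OB}(\tau_{gf}\,\tau_g^{-1}\tau_g\,\tau)\cong S^*(\Sigma_f+\Sigma_g)=S^*\Sigma_0 .$$
By (4), Lemma 5 and (5),
$$Y(\iota,\sigma)\cong\mathrm{OB}(\tau_f\,\tau^{-1}\tau_g\tau)\cong\mathrm{OB}(\tau_f\tau_g)\cong S^*(\Sigma_f-\Sigma_g)=S^*\Sigma_1 .$$
The two left sides are contactomorphic by Proposition 2. ∎

## 5. Proof of Theorem B

**Lemma 7.** *For even $n\ge8$, every Stein filling $W$ of $S^*S^n$ is diffeomorphic to a $D^n$-bundle over $S^n$ with Euler number $\pm2$.*

*Proof.* **Homology.** The boundary $Y=S^*S^n$ is $(n-2)$-connected, with $H_{n-1}(Y)=\mathbb Z/2$ and $H_n(Y)=0$. The domain $W$ has handles of index at most $n$. So $W$ is $(n-2)$-connected, $H_n(W)$ is free, and its higher homology vanishes.

Let $d$ be the determinant of the intersection form of $W$. The exact sequence
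$$0\to H_n(W)\to H^n(W)\to\mathbb Z/2\to H_{n-1}(W)\to0$$
gives $2=|d|\cdot|H_{n-1}(W)|^2$. Hence $H_{n-1}(W)=0$ and $|d|=2$. In particular $H_n(W)\neq0$. We show that its rank is one.

**A compactification.** Let $Q\subset\mathbb{CP}^{n+1}$ be a smooth quadric and $D\subset Q$ a smooth hyperplane section. The complement $Q\setminus D$ is symplectically an open disc bundle in $T^*S^n$. Replace a smaller disc bundle by a rescaled and collared copy of $W$. This gives a closed symplectic manifold $X$ that agrees with $Q$ near $D$.

The pair $(X,D)$ is $(n-1)$-connected. So $X$ is simply connected, and $H_2(X)$ is generated by the class $\ell$ of a line in $D$, with $c_1(\ell)=n$. Thus $X$ is monotone. It has an associative quantum product $*$ on $H^*(X;\mathbb Q)[t]$, with $\deg t=2n$ [MS, Chapter 11].

**A line count.** We claim that
$$\mathrm{GW}_\ell(\mathrm{pt},\mathrm{PD}(\ell))=1.\tag{6}$$
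Use a compatible almost complex structure that is standard near $D$. Choose a point $x\in D$ and a line $L\subset D$ that is not contained in the tangent hyperplane to $Q$ at $x$. Then $x\notin L$.

There is no bubbling in the generating class $\ell$. A sphere in this class through $x$ and $L$ meets $D$ in two distinct points. Since $\ell\cdot D=1$, positivity of intersections forces it to lie in $D$. So the count is the same as in $Q$.

In $Q$, all lines are regular. Those through $x$ sweep out the tangent hyperplane section, which $L$ meets transversally in one point. This proves (6).

**Associativity.** Let $H=\mathrm{PD}[D]$. Then $H^n=2\,\mathrm{pt}$ and $H^{n-1}=2\,\mathrm{PD}(\ell)$. There are no quantum corrections in degrees below $2n$. So (6) and the divisor axiom give
$$H^{*n}=2\,\mathrm{pt}+2t.$$

Let $E$ be the image of $H^n(W,\partial W;\mathbb Q)$ in $H^n(X;\mathbb Q)$. The intersection form of $W$ is nondegenerate. So $E\cong H_n(W;\mathbb Q)$, and the pairing $\langle\ ,\ \rangle$ is nondegenerate on $E$.

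For $a\in E$ we have $H*a=H\cup a=0$. Hence $H^{*n}*a=0$, that is,
$$\mathrm{pt}*a=-ta.$$
It follows that $\mathrm{GW}_\ell(a,b,\mathrm{pt})=-\langle a,b\rangle$ for $a,b\in E$, and so
$$a*b=\langle a,b\rangle(\mathrm{pt}-t).$$
For $a,b,c\in E$, associativity now gives
$$-2t\,\langle a,b\rangle\,c=(a*b)*c=a*(b*c)=-2t\,\langle b,c\rangle\,a .$$
Choosing $a,b$ with $\langle a,b\rangle\ne0$ shows that $\dim E=1$.

So $W$ is homotopy equivalent to $S^n$. Represent a generator of $\pi_n(W)$ by an embedded sphere. The complement of a tubular neighbourhood is a simply connected $h$-cobordism, hence a product. The Euler number is $\pm2$ because $|d|=2$. ∎

For even $n$, a rank $n$ vector bundle over $S^n$ is determined by its Euler number and its stable class. So a filling as in Lemma 7 is diffeomorphic to $D^*S^n$ whenever the bundle is stably trivial.

*Proof of Theorem B(2).* The stable class of the bundle pulls back to the stable tangent bundle of $\partial W=S^*S^n$, which is trivial. The $n$-skeleton of $\partial W$ is $S^{n-1}\cup_2e^n$, and it maps to the base by the pinch map. So the kernel of the pullback on $\widetilde{KO}(S^n)$ is contained in $2\widetilde{KO}(S^n)$. This group is zero for $n\equiv2\pmod4$, so the bundle is stably trivial. ∎

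*Proof of Theorem B(1).* Let $\Sigma$ lie in the odd part of $\Theta_n$. Then $\Sigma\in2\Theta_n$. By Theorem A, the Stein domain $D^*\Sigma$ fills $S^*S^n$. It is stably parallelisable [KM], so it is diffeomorphic to $D^*S^n$ by Lemma 7.

Suppose that $\Sigma'$ also has odd order and that $T^*\Sigma'$ is symplectomorphic to $T^*\Sigma$. Then $\Sigma'$ is a Lagrangian submanifold of $T^*\Sigma$. By Theorem 1, $2(\Sigma\mp\Sigma')=0$, so $\Sigma'=\pm\Sigma$. There are $(k+1)/2$ classes up to sign. ∎

## 6. Proof of Theorem C

In this section $M=T^*S^8$, and $K$ is the fibre over a pole. We clutch with a loop of the kind considered in [DE].

**A loop of symplectomorphisms.** Choose the profile of $\tau$ with $\theta'\neq0$ wherever $0<|\theta|<\pi$. Away from the poles, $\tau(K)$ is then the graph of an exact $1$-form.

Let $U\subset S^8$ be a small open disc away from the poles. Translate this graph to zero over $U$. This moves only a compact part of $\tau(K)$, so it can be done by a compactly supported Hamiltonian diffeomorphism. We obtain $\varphi\in\mathrm{Symp}_c(M)$ such that $\varphi(K)\cap T^*U$ is the zero section $U$.

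Let $\nu\in\Theta_{10}$ have order $3$. By (T2), it is represented by the suspension of a loop $f_t\in\mathrm{Diff}_c(U)$, with $t\in\mathbb R/\mathbb Z$ and $f_t=\mathrm{id}$ near $t=0$. Since $64\nu=\nu$, we may take this loop to be a $64$-fold iterate. Put
$$\gamma_t=\varphi^{-1}\hat f_t\,\varphi\,\hat f_t^{-1}\in\mathrm{Symp}_c(M).$$
Each $\gamma_t$ preserves $K$. It acts as $f_t$ on the disc $\varphi^{-1}(U)\subset K$ and as the identity on the rest of $K$. The compactly supported Hamiltonian $H_t$ of the loop is therefore constant on $K$, and so it vanishes there.

**The filling.** Use coordinates $s=\pi|\zeta|^2$ and $t=\arg\zeta/2\pi$ on $\mathbb C\setminus0$. With the appropriate sign for $H_t$, the map
$$\Gamma(v,s,t)=\big(\gamma_t(v),\ s+H_t(\gamma_t(v)),\ t\big)$$
is symplectic. For $R>\max|H_t|$, put
$$\widehat W=\big(M\times\{s\le R\}\big)\ \cup_\Gamma\ \Gamma\big(M\times\{s\ge R\}\big).$$
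This symplectic manifold agrees with $M\times\mathbb C$ outside a compact set. It is homotopy equivalent to $S^8$, so $H^2_c(\widehat W;\mathbb R)=0$. Hence the standard Liouville form near infinity extends to a primitive on $\widehat W$. A large copy of $\partial(V\times\mathbb D)$ then bounds a Liouville filling $W$.

**It is smoothly standard.** Smoothly, $\widehat W$ is obtained by clutching with $(v,t)\mapsto(\gamma_t(v),t)$. This map is supported in a copy of $D^*S^8\times[0,1]\cong S^8\times D^9$. Its class in $\pi_0\mathrm{Diff}_\partial(S^8\times D^9)$ is a $64$th power, so it suffices to show that $64$th powers in this group are trivial.

Let $F\in\mathrm{Diff}_\partial(S^8\times D^9)$, and put $\Delta=\{\mathrm{pt}\}\times D^9$.

1. The homotopy class of $F|_\Delta$ relative to the boundary defines a homomorphism to $\pi_9(S^8)=\mathbb Z/2$. So $F^2|_\Delta$ is homotopic to the inclusion.
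2. Embeddings of a $9$-disc in a $7$-connected $17$-manifold that are homotopic relative to the boundary are isotopic [H]. So $F^2$ may be assumed to fix $\Delta$ pointwise.
3. Its normal derivative gives a class in $\pi_9(SO(8))=(\mathbb Z/2)^3$. So $F^4$ may be assumed to fix a neighbourhood of $\Delta$, and hence to be supported in a $17$-disc.
4. Since $|\Theta_{18}|=16$ [KM], the map $F^{64}$ is isotopic to the identity.

**It is not symplectically standard.** Since $H_t$ vanishes on $K$, the map $\Gamma$ preserves $K\times(\mathbb C\setminus0)$ together with its coordinates $(s,t)$. So the two pieces of $K\times\mathbb C$ glue to a submanifold $C\subset\widehat W$. It has a projection $\pi:C\to\mathbb C$ with $\omega|_C=\pi^*\omega_{\mathbb C}$.

The manifold $C$ is obtained from $K\times\mathbb C=\mathbb R^{10}$ by cutting along a $9$-disc and regluing by the suspension of $f_t$. Capping its standard end therefore gives the homotopy sphere $\pm\nu$. The graph of $\pi$ is a Lagrangian copy of $C$ in $\widehat W\times\overline{\mathbb C}$.

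Suppose that a symplectomorphism $\widehat W\to M\times\mathbb C$ is the identity outside a compact set. It carries this graph to a Lagrangian in $M\times\mathbb C\times\overline{\mathbb C}$ that agrees, outside a compact set, with the product of $K$ and the diagonal.

Identify $\mathbb C\times\overline{\mathbb C}$ linearly with $T^*\mathbb R^2$ so that the diagonal is a fibre. Embed $S^8\times\mathbb R^2$ as an open subset of $\mathbb R^{10}$. We obtain a Lagrangian copy of $C$ in $T^*\mathbb R^{10}$ that agrees with a linear Lagrangian plane outside a compact set.

Shrink it and insert it in a Darboux ball on the zero section of $T^*S^{10}$. This gives a Lagrangian embedding of the homotopy sphere $\pm\nu$ in $T^*S^{10}$. Since $\nu$ has order $3$, this contradicts Theorem 1. ∎
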